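\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}

\title[Fermat's Last Theorem over fields of $q$-series]{Fermat's Last Theorem over fields of modular functions and arithmetic power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $x^n+y^n=1$ has a non-constant solution in modular functions for congruence subgroups if and only if $n\in\{1,2,3,4,6,8\}$. We also prove that the Fermat equation has a non-trivial solution in Harbater's ring $\Z\{q\}$, of integer power series converging on the open unit disc, if and only if $n\leq 4$. In particular, the fraction field of $\Z\{q\}$ is not ample.
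\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a positive integer. By the theorem of Wiles \cite{Wiles}, if $n\geq 3$ then every rational solution to
\begin{equation}\label{Fermat}
x^n+y^n=1
\end{equation}
is trivial, meaning that $xy=0$. Over fields of $q$-series there are famous non-trivial solutions. Jacobi's theta functions satisfy $\theta_2^4+\theta_4^4=\theta_3^4$, Weber's functions satisfy $\mathfrak{f}_1^8+\mathfrak{f}_2^8=\mathfrak{f}^8$, and Borwein and Borwein \cite{BB} found a cubic analogue of Jacobi's identity. We ask which exponents can occur.

Write $\cM=\bigcup_N\C(X(N))$ for the field of modular functions for congruence subgroups. The Fermat curve of degree $n$ is parametrised by the $n$-th roots of $\lambda(\tau)$ and $1-\lambda(\tau)$, where $\lambda(\tau)$ is Legendre's function, but these roots lie in $\cM$ only when $n\mid 8$ (see Phillips and Sarnak \cite{PS}). This leaves open the existence of other parametrisations. Tu and Yang \cite{TY} showed that for $k\geq 3$ the Fermat curve of degree $2^k$ is not isomorphic to $X_0(2^{2k+2})$, although the genera agree. Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP} studied the general problem of which curves are dominated by modular curves. For Fermat curves, complex multiplication on the Jacobian gives an obstruction. It disappears when the Jacobian is isogenous to a product of elliptic curves, as happens for $n=6$ and $n=12$ (see Koblitz \cite{Kob}). These two exponents turn out to behave differently.

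\begin{thm}\label{thm:modular}
Equation \eqref{Fermat} has a non-constant solution over $\cM$ if and only if $n\in\{1,2,3,4,6,8\}$.
\end{thm}

Our proof for $n=12$ uses only the integrality and convergence of $q$-expansions. For a number field $K$, let $\OO_K\{q\}$ be the ring of series in $\OO_K[[q]]$ that converge for $|q|<1$ under every embedding $K\to\C$, and let $\cH_K$ be its fraction field. Neither condition alone restricts the exponent: for every $n$ there are non-constant solutions to \eqref{Fermat} in $\Z[[q]]$, and also in meromorphic functions on the unit disc.

\begin{thm}\label{thm:Z}
Equation \eqref{Fermat} has a non-trivial solution over $\cH_\Q$ if and only if $n\leq 4$.
\end{thm}

\begin{thm}\label{thm:K}
Let $K$ be a number field, and suppose $n\in\{10,12\}$ or $n\geq 14$. Every solution to \eqref{Fermat} over $\cH_K$ has $x,y\in K$.
\end{thm}

These results also decide a question in field arithmetic. Following Pop \cite{Pop1}, a field $F$ is \emph{ample} (or \emph{large}) if every curve over $F$ with a smooth $F$-point has infinitely many $F$-points. Ample fields are the usual setting for patching methods in Galois theory. Harbater \cite{Har} used patching to realise every finite group as a Galois group over $\cH_\Q$, and Fehm and Paran \cite{FP2} extended this to a class of split embedding problems. The fraction field of $\Z[[q]]$ is ample by Pop \cite{Pop2}, and so are the analogues of $\cH_\Q$ for closed discs of radius less than $1$, by Fehm and Paran \cite{FP1}. To our knowledge it has remained open whether $\cH_\Q$ is ample; see \cite{BF} for a survey of the subject.

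\begin{cor}\label{cor:ample}
None of the fields $\cH_K$ is ample, and neither is $\cM$.
\end{cor}

The paper is organised as follows. In Section \ref{sec:approach} we set up the method, which is to bound one Taylor coefficient of a solution at every place. Section \ref{sec:finite} treats the finite places and Section \ref{sec:infinite} the infinite places. In Section \ref{sec:elim} we prove Theorem \ref{thm:Z}, and Theorem \ref{thm:K} for $n\geq 17$. In Section \ref{sec:small} we deal with the small exponents, which completes the proofs of Theorems \ref{thm:modular} and \ref{thm:K}. In Section \ref{sec:ample} we prove Corollary \ref{cor:ample} and describe the five exponents that remain undecided over general $\cH_K$.

\section{The adelic approach}\label{sec:approach}

Let $F_n:X^n+Y^n=Z^n$ be the Fermat curve, with $x=X/Z$ and $y=Y/Z$. From now on $\lambda$ denotes the function
\[
\lambda=x^n:F_n\to\PP^1.
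\]
This is a Galois cover, ramified only above $0$, $1$ and $\infty$, each with index $n$. If $\varepsilon^n=-1$, the automorphisms
\begin{equation}\label{eqn:sym}
(x,y)\mapsto(y,x),\qquad (x,y)\mapsto(1/x,\;\varepsilon y/x)
\end{equation}
induce $\lambda\mapsto 1-\lambda$ and $\lambda\mapsto 1/\lambda$.

\begin{lem}\label{lem:qexp}
If \eqref{Fermat} has a non-constant solution over $\cM$, then it has one over $\cH_K$ for some number field $K$.
\end{lem}

\begin{proof}
A non-constant solution gives a non-constant morphism $X(N)\to F_n$ over $\C$. Both curves are defined over $\overline{\Q}$, so by specialisation there is such a morphism over $\overline{\Q}$. The function field of $X(N)$ over $\overline{\Q}$ is generated by $j$ and the Fricke functions of level $N$ \cite[Sections 6.1--6.2]{ShBook}. These are rational expressions in Eisenstein series. After scaling, those series lie in $\Z[\zeta_N][[q]]$, where $q=e^{2\pi i\tau/N}$, and their coefficients have polynomial growth under every embedding.
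\end{proof}

Suppose $(x,y)$ is a non-constant solution to \eqref{Fermat} over $\cH_K$. We regard $x$, $y$ and $\lambda=x^n$ as elements of $K((q))$. Each embedding $\sigma:K\to\C$ makes them meromorphic functions on the complex open unit disc $\DD$. Each prime $\fp\mid p$ of $K$ makes them meromorphic functions on the open unit disc $D_p$ over $\C_p$. In either case we obtain a non-constant analytic map from the disc to $F_n$.

We shall construct, from the first non-constant term of $\lambda$, a non-zero algebraic integer whose conjugates all have absolute value less than $1$. This is impossible, as its norm is a non-zero integer. The comparison of radii at all places goes back to the Borel--Dwork and P\'olya--Bertrandias theorems (see \cite{BC}). Conformal radii attached to triangle groups are also used by Calegari, Dimitrov and Tang \cite{CDT}. Our tasks are the following.
\begin{enumerate}
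\item Show that $x$ and $y$, which are only quotients of integral series, are themselves $\fp$-integral up to the symmetries \eqref{eqn:sym}.
\item Bound the first non-constant term of $\lambda$ at the infinite places.
\item Improve the $\fp$-adic bounds when $n<17$.
\end{enumerate}

\section{Bounding the solution at the finite places}\label{sec:finite}

In this section curves are Berkovich analytic curves over $\C_p$. We use the following standard facts; see \cite[Chapter 4]{Ber}, where they lead to a non-archimedean Picard theorem.
\begin{enumerate}[(i)]
\item A point of type $2$ has a genus, namely that of its residue curve. The points of positive genus on a smooth projective curve correspond to the components of positive genus in a semistable reduction. A disc has no such points.
\item Under a non-constant morphism, every preimage of a point of positive genus has positive genus. Hence the image of a disc contains no point of positive genus.
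\item The line $\PP^1$ is a tree. Removing the Gauss point leaves a disjoint union of open discs indexed by $\PP^1(\overline{\F}_p)$, which we call residue classes.
\end{enumerate}
Let $\Omega\subset\PP^1$ be the image under $\lambda$ of the set of points of positive genus on $F_n$.

\begin{lem}\label{lem:Omega}
Suppose that $n\geq 5$, or that $n\geq 3$ and $p\nmid n$. Then $\Omega$ contains the Gauss point or meets two residue classes.
\end{lem}

\begin{proof}
If $p\nmid n$, the plane model of $F_n$ has good reduction, and the corresponding point of positive genus lies above the Gauss point. So suppose $n\geq 5$.

The Jacobian of $F_n$ has complex multiplication \cite{KR}, and so has potentially good reduction \cite[Theorem 6]{ST}. The same then holds for any curve $C$ dominated by $F_n$. Thus the dual graph of a semistable reduction of $C$ is a tree, and the genera of its components add up to the genus of $C$. If $C$ has positive genus, it therefore has a point of positive genus. In particular $\Omega\neq\emptyset$.

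Suppose that $\Omega$ lies in a single residue class. By \eqref{eqn:sym}, this class is fixed by $\lambda\mapsto 1-\lambda$ and $\lambda\mapsto 1/\lambda$. Hence $p=3$, and it is the class of $-1$. Let $C$ be the smooth projective model of
\[
w^n=\lambda^3(1-\lambda),
\]
which is dominated by $F_n$ via $w=x^3y$. Its genus $g$ is positive, since
\[
2g-2=n-1-\gcd(n,3)-\gcd(n,4)\geq 0.
\]
The derivative of $\lambda^3(1-\lambda)$ at $\lambda=-1$ is non-zero modulo $3$. So the displayed model is smooth at the points of its special fibre above $-1$, and the preimage in $C$ of the class of $-1$ is a disjoint union of open discs. A point of positive genus on $C$ must therefore lie outside this preimage. By (ii) its image in $\PP^1$ belongs to $\Omega$, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:class}
Let $n$ and $p$ be as in Lemma \ref{lem:Omega}. Let $x,y$ be meromorphic functions on $D_p$ satisfying \eqref{Fermat}. Then $x^n$ maps $D_p$ into a single residue class.
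\end{lem}

\begin{proof}
We may suppose that $x$ is non-constant. Let $I\subset\PP^1$ be the image of $D_p$ under $x^n$; this is a connected set. Since $F_n\to\PP^1$ is Galois, every point of $F_n$ above $\Omega$ has positive genus. By (ii), we have $I\cap\Omega=\emptyset$.

Suppose that $I$ does not lie in one residue class. Then it contains the Gauss point, so there is a closed disc $B\subset D_p$ on which $x^n$ has non-constant reduction $h\in\overline{\F}_p(t)$. Write $x^n=P/Q$, where $P,Q$ are coprime analytic functions on $B$ of supremum norm $1$.

Let $(a_0:a_1)\in\PP^1(\C_p)$, with $\max(|a_0|,|a_1|)=1$, and suppose its reduction differs from $h(\infty)$. Then $h$ takes this value at some $t_0\in\overline{\F}_p$. The reduction of $a_1P-a_0Q$ is thus a non-zero polynomial with a root, and so $a_1P-a_0Q$ has a zero in $B$. We conclude that $I$ contains all the $\C_p$-points of every residue class, with at most one class excepted.

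The Gauss point lies in $I$, hence not in $\Omega$. By Lemma \ref{lem:Omega}, some $\omega\in\Omega$ lies in a class that is not excepted. As $\omega$ has type $2$, it lies on the path from the Gauss point to a $\C_p$-point of that class. Since $I$ is connected, $\omega\in I$. This is a contradiction.
\end{proof}

Write $\OO_\fp$ for the completion of $\OO_K$ at $\fp$.

\begin{lem}\label{lem:integral}
Let $n\geq 5$, and let $(x,y)$ be a solution to \eqref{Fermat} over $\cH_K$. If $\lambda(0)\in\OO_\fp$, then $x,y\in\OO_\fp[[q]]$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:class} we have $|\lambda|\leq 1$ on $D_p$, and hence $|x|\leq 1$ and $|y|\leq 1$. So $x$ and $y$ have no poles, and their Taylor coefficients have absolute value at most $1$.
\end{proof}

\section{Bounding the solution at the infinite places}\label{sec:infinite}

Let $n\geq 4$, so that $F_n(\C)$ has universal cover $\DD$. Let $\Lambda_n:\DD\to\PP^1$ be the composite of a universal covering map with $\lambda$. Let $x,y$ be non-constant meromorphic functions on $\DD$ satisfying \eqref{Fermat}, with
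\begin{equation}\label{eqn:lead}
x^n=\lambda_0+cq^e+\cdots,\qquad c\neq 0,\quad e\geq 1.
\end{equation}
We may choose the covering map so that $x^n=\Lambda_n\circ g$, where $g:\DD\to\DD$ is holomorphic and $g(0)=0$. By Cauchy's inequality, every Taylor coefficient of $g$ has absolute value at most $1$. Hence $|c|$ is at most the absolute value of the first non-zero Taylor coefficient of $\Lambda_n-\lambda_0$ at $0$.

\subsection{$\lambda_0=0$}
Here we compute that coefficient exactly.

\begin{lem}\label{lem:cusp}
Suppose $\lambda_0=0$. If $n\geq 5$ then $|c|<32$. If $n\geq 10$ then $|c|<16\exp(10/n^2)$.
\end{lem}

\begin{proof}
After a rotation, $\Lambda_n(z)=\rho^nz^n+\cdots$ with $\rho>0$, and we must bound $\rho^n$. Let $\alpha=1/n$. The function $\Lambda_n$ maps a hyperbolic triangle with all angles $\pi\alpha$, and one vertex at $0$, conformally onto a half-plane. By Schwarz's theory of triangle functions \cite[Part Seven]{Car}, its inverse is $s/\rho$, where
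\[
s(\lambda)=\lambda^{\alpha}\,
\frac{{}_2F_1\!\left(\frac{1+\alpha}{2},\frac{1-\alpha}{2};1+\alpha;\lambda\right)}
{{}_2F_1\!\left(\frac{1-\alpha}{2},\frac{1-3\alpha}{2};1-\alpha;\lambda\right)}.
\]
Gauss's summation formula gives
\[
s(1)=\frac{\Gamma(1+\alpha)\,\Gamma\!\left(\frac{1-\alpha}{2}\right)}{\Gamma(1-\alpha)\,\Gamma\!\left(\frac{1+3\alpha}{2}\right)}.
\]
The side length $\ell$ of the triangle, in curvature $-1$, satisfies $\cosh\ell=\cos\pi\alpha/(1-\cos\pi\alpha)$. Therefore
\[
\frac{s(1)^2}{\rho^2}=\tanh^2(\ell/2)=2\cos\pi\alpha-1=\frac{\cos(3\pi\alpha/2)}{\cos(\pi\alpha/2)}.
\]
By the reflection formula,
\[
\rho^2=\frac{\Gamma(1+\alpha)^2}{\Gamma(1-\alpha)^2}\cdot
\frac{\Gamma\!\left(\frac{1-\alpha}{2}\right)\Gamma\!\left(\frac{1-3\alpha}{2}\right)}
{\Gamma\!\left(\frac{1+\alpha}{2}\right)\Gamma\!\left(\frac{1+3\alpha}{2}\right)}.
\]
Inserting the Taylor series of $\log\Gamma$ at $1$ and at $1/2$, we obtain
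\[
\log\frac{\rho^n}{16}=\sum_{\substack{k\geq 3\\ k\text{ odd}}}\frac{\gamma_k}{n^{k-1}},
\qquad
\gamma_k=\frac{\zeta(k)}{k}\Big((1-2^{-k})(1+3^k)-2\Big).
\]
Now $\gamma_3=\frac{15}{2}\zeta(3)<9.02$, and $\gamma_k<0.21\cdot 3^k$ for $k\geq 5$. Summing the geometric series gives
\[
\log\frac{\rho^n}{16}<\frac{1}{n^2}\left(9.02+\frac{52}{n^2-9}\right).
\]
The right-hand side is less than $1/2<\log 2$ for $n\geq 5$, and less than $10/n^2$ for $n\geq 10$.
\end{proof}

\subsection{$\lambda_0\neq 0,1$}
Here a cruder bound is enough. We need two results from \cite{Ahl}.

\begin{thm}[Ahlfors]\label{thm:Ahlfors}\leavevmode
\begin{enumerate}[(i)]
\item Let $G$ be holomorphic on $\DD$, and let $0<r<\frac{\sqrt3}{4}|G'(0)|$. Then $G$ maps some subdomain of $\DD$ biholomorphically onto a disc of radius $r$.
\item Let $\mu\geq 0$ be continuous on $\DD$. Suppose that $\mu|dz|$ is a smooth metric of curvature $-4$ wherever $\mu>0$. Then $\mu\leq 1/(1-|z|^2)$.
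\end{enumerate}
\end{thm}

\begin{lem}\label{lem:generic}
Suppose $n\geq 6$ and $\lambda_0\neq 0,1$. Then $|c|<8\,|\lambda_0(1-\lambda_0)|^{2/3}$.
\end{lem}

\begin{proof}
The form $\xi=(\lambda(1-\lambda))^{-2/3}d\lambda$ is a nowhere vanishing holomorphic differential on $F_3$. Its integral identifies the universal cover of $F_3$ with $\C$. By the Schwarz--Christoffel formula, the points of $\C$ above $\lambda=0,1,\infty$ are the vertices of a tiling by equilateral triangles of side
\[
L=\int_0^1\xi=\frac{\Gamma(1/3)^2}{\Gamma(2/3)}=5.29\ldots<6.
\]
Let $G:\DD\to\C$ be a lift of the natural map $F_6\to F_3$ to the universal covers. Since $F_6\to F_3$ is ramified at every point above $\lambda=0,1,\infty$, every preimage of a vertex is a critical point of $G$. Any disc of radius greater than $L/\sqrt3$ contains a vertex. Applying Theorem \ref{thm:Ahlfors}(i) to the composites of $G$ with automorphisms of $\DD$, we find that $(1-|z|^2)|G'(z)|\leq 4L/3$.

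Let $\delta$ be the metric on $\PP^1\setminus\{0,1,\infty\}$ with $\Lambda_6^*\delta=|dz|/(1-|z|^2)$. We have just shown that $|\xi|\leq(4L/3)\delta$. If $n>6$, then $\Lambda_n^*\delta$ has size $|z-z_0|^{n/6-1}|dz|$ near any point $z_0$ above $0$, $1$ or $\infty$, and so extends continuously by zero. Theorem \ref{thm:Ahlfors}(ii) now gives, for all $n\geq 6$,
\[
\Lambda_n^*|\xi|\leq\frac{4L}{3}\cdot\frac{|dz|}{1-|z|^2}.
\]
Evaluating at $z=0$ proves the lemma, as $4L/3<8$.
\end{proof}

\section{Eliminating non-constant solutions}\label{sec:elim}

\begin{lem}\label{lem:tocusp}
Let $n\geq 8$, and let $(x,y)$ be a non-constant solution to \eqref{Fermat} over $\cH_K$. Then $\lambda(0)\in\{0,1,\infty\}$.
\end{lem}

\begin{proof}
We may enlarge $K$ to contain the $2n$-th roots of unity. Suppose the conclusion fails. With notation as in \eqref{eqn:lead}, let
\[
\beta=\frac{c^3}{n^3\lambda_0^2(1-\lambda_0)^2}\in K^*.
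\]
Each of the symmetries \eqref{eqn:sym} replaces $\beta$ by $-\beta$.

Let $\fp$ be a prime of $K$. Using these symmetries, we may suppose that $\lambda_0\in\OO_\fp$ and $1-\lambda_0\in\OO_\fp^*$. Write $x=x_0+x_eq^e+\cdots$, so that $c=nx_0^{n-1}x_e$. By Lemma \ref{lem:integral},
\[
\beta=\frac{x_0^{n-3}x_e^3}{(1-\lambda_0)^2}\in\OO_\fp.
\]
Thus $\beta$ is a non-zero algebraic integer. But Lemma \ref{lem:generic} gives $|\sigma(\beta)|<(8/n)^3\leq 1$ for every embedding $\sigma$, a contradiction.
\end{proof}

We call a non-constant solution \emph{normalised} if $x(0)=0$ and $y(0)=1$. Suppose $n\geq 8$ and $K$ contains the $2n$-th roots of unity. By Lemma \ref{lem:tocusp}, any non-constant solution can be normalised by applying \eqref{eqn:sym} and multiplying $y$ by an $n$-th root of unity. A normalised solution has the form
\begin{equation}\label{eqn:ab}
x=aq^k+\cdots,\qquad y=1-bq^{nk}+\cdots,\qquad b=\frac{a^n}{n}\neq 0.
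\end{equation}

\begin{lem}\label{lem:b}
Let $n\geq 5$, and let $(x,y)$ be a normalised solution over $\cH_K$. Then $x,y\in\OO_K[[q]]$, and in particular $a,b\in\OO_K$. For every embedding $\sigma$ we have $|\sigma(a)|^n<32$. If $n\geq 10$, then
\begin{equation}\label{eqn:bbound}
|\sigma(b)|<\frac{16}{n}\exp(10/n^2).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:integral} at every prime, and Lemma \ref{lem:cusp} with $c=\sigma(a)^n$.
\end{proof}

Since $16\exp(10/17^2)<16.6$, the right-hand side of \eqref{eqn:bbound} is less than $1$ for $n\geq 17$. This proves Theorem \ref{thm:K} for $n\geq 17$.

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Let $n\geq 5$, and suppose $(x,y)$ is a non-trivial solution over $\cH_\Q$. By Fermat's Last Theorem \cite{Wiles}, the solution is non-constant, and its value at $q=0$ is a point of $F_n(\Q)$ with $XYZ=0$. Permuting the coordinates and changing signs, we may move this point to $(0:1:1)$ by an automorphism defined over $\Q$. So we may suppose that the solution is normalised, still with $K=\Q$.

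By Lemma \ref{lem:b}, $a$ is a non-zero integer and $n\mid a^n$. Hence $|a|\geq 2$ and $|a|^n\geq 32$, contradicting the same lemma.

For $n=4$, and so also for $n=1$ and $2$, a non-trivial solution is given by Jacobi's identity
\[
\Big(\sum_{k\in\Z}q^{(2k+1)^2}\Big)^4+\Big(\sum_{k\in\Z}(-1)^kq^{4k^2}\Big)^4=\Big(\sum_{k\in\Z}q^{4k^2}\Big)^4.
\]
For $n=3$ we use the cubic theta identity of \cite{BB}. Its three series lie in $\Z\{q\}$ once $q$ is replaced by $q^3$.
\end{proof}

\section{Small exponents}\label{sec:small}

In Sections \ref{ss:16} and \ref{ss:12}, we suppose that $K$ contains the $2n$-th roots of unity and that $(x,y)$ is a normalised solution over $\cH_K$. In each case we find an extra factor dividing $b$, and so contradict \eqref{eqn:bbound}.

\subsection{$n=16$}\label{ss:16}
We use an elliptic quotient of $F_{16}$. Setting $u=y^8$ and $v=x^8y^4$ gives a point on
\[
E:\;v^2=u-u^3,\qquad\text{with}\quad\lambda=1-u^2.
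\]
The $3$-division polynomial of $E$ is $3u^4-6u^2-1=3\lambda^2-4$. So every point of $E$ with $\lambda=2/\sqrt3$ has order $3$.

Let $\fp\mid 2$. The curve $E$ has $j$-invariant $1728$, and so has good reduction over $\C_2$. By fact (ii) of Section \ref{sec:finite}, the image of $D_2$ in $E$ avoids the point of genus $1$. Being connected, it lies in a single fibre of the reduction map. The image of $q=0$ is the point $(1,0)$, of order $2$. Reduction is injective on $3$-torsion, so this fibre contains no point of order $3$. Therefore $\lambda$ omits the value $2/\sqrt3$ on $D_2$.

An analytic function on $D_2$ without zeros has constant absolute value. As $\lambda(0)=0$, we obtain $|\lambda-2/\sqrt3|=|2|$, and hence $|\lambda|\leq|2|$, throughout $D_2$. Thus in $\OO_\fp[[q]]$ we have
\[
(y-1)^{16}\equiv y^{16}-1=-\lambda\equiv 0\pmod 2.
\]
By \eqref{eqn:ab}, $b^{16}/2$ is an algebraic integer. By \eqref{eqn:bbound} its conjugates have absolute value less than $\exp(10/16)/2<1$, a contradiction.

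\subsection{$n=10,12,14,15$}\label{ss:12}
Here we apply Lemma \ref{lem:class} to a second Fermat equation, built from two factors of $y^n-1$.

\begin{lem}\label{lem:tame}
Let $p\mid n$ be prime, and let $\zeta$ be a primitive $p$-th root of unity. Suppose $n$ has a divisor $m\geq 3$ with $p\nmid m$. Then $b/(\zeta-1)\in\OO_K$.
\end{lem}

\begin{proof}
As $\zeta-1$ is a unit away from $p$, it is enough to work at a prime $\fp\mid p$. Recall that $x,y\in\OO_\fp[[q]]$. The factors on the left of
\[
\prod_{\omega^n=1}(y-\omega)=-x^n
\]
have no zeros in common in $D_p$, so all their zeros have multiplicity divisible by $n$. By Weierstrass preparation, each factor is the product of a constant, the $n$-th power of a polynomial, and an element of $1+q\OO_\fp[[q]]$. Since $p\nmid m$, the last of these has an $m$-th root in $\OO_\fp[[q]]$. It follows that
\[
\mu=\frac{y-1}{\zeta-1}\qquad\text{and}\qquad 1-\mu=\frac{\zeta-y}{\zeta-1}
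\]
are $m$-th powers of analytic functions on $D_p$. By Lemma \ref{lem:class} with exponent $m$, the function $\mu$ takes values in a single residue class. As $\mu(0)=0$, we have $|\mu|<1$ on $D_p$. So the coefficients of $\mu$ are $\fp$-integral, and its leading coefficient is $-b/(\zeta-1)$.
\end{proof}

By \eqref{eqn:bbound} we have $|\sigma(b)|<18/n$. For $n=10,12,14$ we take $p=2$, and $m=5,3,7$ respectively. Then $b/2$ is an algebraic integer whose conjugates have absolute value less than $9/n<1$. For $n=15$ we take $p=3$ and $m=5$, and the conjugates of $b/(\zeta-1)$ have absolute value less than $18/(15\sqrt3)<1$. Each case is impossible, and this completes the proof of Theorem \ref{thm:K}.

\subsection{$n=5,7,9,11,13$}\label{ss:odd}
By Lemma \ref{lem:qexp} and Theorem \ref{thm:K}, these are the only exponents still to be excluded over $\cM$. We use the following consequence of \cite[Propositions 1.5 and 1.6]{Shimura}.

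\begin{thm}[Shimura]\label{thm:Shimura}
Let $A_f$ be the abelian variety attached to a newform $f$ of weight $2$. If $A_f$ has a non-zero abelian subvariety of CM type over $\C$, then $A_f$ is isogenous over $\C$ to a power of an elliptic curve.
\end{thm}

\begin{lem}
Let $n\geq 5$ be odd. There are no non-constant solutions to \eqref{Fermat} over $\cM$.
\end{lem}

\begin{proof}
Suppose $X(N)$ dominates $F_n$. The curve $X(N)$ is itself dominated by $X_1(N^2)$, whose Jacobian is isogenous to a product of varieties $A_f$. The classical substitution $u=xy$, $v=x^n-y^n$ (see for example \cite[Section 6]{KJ}) maps $F_n$ onto the hyperelliptic curve
\[
H:\;v^2=1-4u^n.
\]
The automorphism $u\mapsto\zeta_nu$ multiplies the holomorphic differential $u^{k-1}du/v$ by $\zeta_n^k$, for $0<k<n/2$. So the Jacobian of $H$ has a factor $A$ with complex multiplication by $\Q(\zeta_n)$ and CM type
\[
\Phi=\{k\in(\Z/n\Z)^*\;:\;0<k<n/2\}.
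\]
By Theorem \ref{thm:Shimura}, the simple factors of $A$ are elliptic curves. Hence $\Phi$ is induced from an imaginary quadratic field. As $1\in\Phi$, it is then a subgroup of $(\Z/n\Z)^*$. But $2$ and $(n-1)/2$ belong to $\Phi$, and their product does not.
\end{proof}

\subsection{$n=6,8$}\label{ss:68}
To finish the proof of Theorem \ref{thm:modular}, it is enough to give solutions for $n=6$ and $n=8$. Weber's functions have level $48$, and $(\mathfrak{f}_1/\mathfrak{f},\,\mathfrak{f}_2/\mathfrak{f})$ is a solution for $n=8$.

\begin{lem}
There is a non-constant solution to \eqref{Fermat} over $\cM$ for $n=6$.
\end{lem}

\begin{proof}
Let $w=3^{1/4}\eta(3\tau)/\eta(\tau)\in\cM$, where $\eta$ is Dedekind's function. Then $t=w^{12}$ is a Hauptmodul for $\Gamma_0(3)$, and
\[
j=\frac{27(t+1)(9t+1)^3}{t}.
\]
The cusps are $t=0$ and $t=\infty$, of widths $1$ and $3$. The only elliptic point is $t=-1$, of order $3$. Since $j^{1/3}$ is a modular function of level $3$, the function
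\[
r=\frac{j^{1/3}w^4}{3(9t+1)}
\]
lies in $\cM$. It satisfies $r^3=1+t=1-s^2$, where $s=iw^6$.

Choose $z$ in an algebraic closure of $\cM$ with $z^3=(1+s)/(1-s)$. Then $\C(z)/\C(t)$ is Galois with group $S_3$. It is ramified only above $t=0,\infty,-1$, with indices $2,2,3$. The function field of $\Gamma_0(3)\cap\Gamma(2)$ is a Galois extension of $\C(t)$ with the same properties. The triangle group of type $(2,2,3)$ has order $6$, so there is only one such extension. Hence $z\in\cM$.

Let $A=(1+s)/(rz)$ and $B=A/z$. These lie in $\cM$, and satisfy $A^3=1+s$ and $B^3=1-s$. Therefore
\[
A^6-B^6=4s=4iw^6.
\]
If $\kappa\in\C$ satisfies $\kappa^6=4i$, then $(\kappa w/A,\;1/z)$ is a non-constant solution to \eqref{Fermat}.
\end{proof}

This completes the proof of Theorem \ref{thm:modular}.

\section{Ample fields and the remaining exponents}\label{sec:ample}

\subsection{Ample fields}
We now prove Corollary \ref{cor:ample}. Let $F$ be $\cH_K$ or $\cM$, and choose a non-constant $t\in F$. Consider the affine curve over $F$ given by
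\[
x^{12}+y^{12}=1,\qquad (tx)^{12}+z^{12}=1.
\]
It has the smooth $F$-point $(0,1,1)$. By Theorems \ref{thm:modular} and \ref{thm:K}, both $x$ and $tx$ are constant at every $F$-point. Hence $x=0$, and there are at most $144$ such points. Thus $F$ is not ample.

\subsection{The remaining exponents over $\cH_K$}
Theorems \ref{thm:modular} and \ref{thm:Z} cover every exponent, but Theorem \ref{thm:K} does not. For $n\in\{1,2,3,4,6,8\}$ there are non-constant solutions over $\cH_K$ for suitable $K$, by Lemma \ref{lem:qexp} and Section \ref{ss:68}. For $n\in\{5,7,9,11,13\}$ we have not decided whether there is a number field $K$ with a non-constant solution over $\cH_K$. The argument of Section \ref{ss:odd} needs modularity, and Lemma \ref{lem:tame} does not apply to prime powers. The integrality of $b$ alone is not enough, since the quantity $\rho^n$ in the proof of Lemma \ref{lem:cusp} always exceeds $16$.

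\begin{thebibliography}{99}

\bibitem{Ahl} L.~V. Ahlfors. An extension of Schwarz's lemma. \emph{Trans. Amer. Math. Soc.}, 43:359--364, 1938.

\bibitem{BGGP} M.~Baker, E.~Gonz\'alez-Jim\'enez, J.~Gonz\'alez and B.~Poonen. Finiteness results for modular curves of genus at least 2. \emph{Amer. J. Math.}, 127:1325--1387, 2005.

\bibitem{BF} L.~Bary-Soroker and A.~Fehm. Open problems in the theory of ample fields. In \emph{Geometric and differential Galois theories}, S\'emin. Congr. 27. Soc. Math. France, 2013.

\bibitem{Ber} V.~G. Berkovich. \emph{Spectral theory and analytic geometry over non-Archimedean fields}. Amer. Math. Soc., 1990.

\bibitem{BB} J.~M. Borwein and P.~B. Borwein. A cubic counterpart of Jacobi's identity and the AGM. \emph{Trans. Amer. Math. Soc.}, 323:691--701, 1991.

\bibitem{BC} J.-B. Bost and A.~Chambert-Loir. Analytic curves in algebraic varieties over number fields. In \emph{Algebra, arithmetic, and geometry, Vol. I}, Progr. Math. 269. Birkh\"auser, 2009.

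\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang. The unbounded denominators conjecture. \emph{J. Amer. Math. Soc.}, 38:627--702, 2025.

\bibitem{Car} C.~Carath\'eodory. \emph{Theory of functions of a complex variable, Vol. 2}. Chelsea, 1954.

\bibitem{FP1} A.~Fehm and E.~Paran. Galois theory over rings of arithmetic power series. \emph{Adv. Math.}, 226:4183--4197, 2011.

\bibitem{FP2} A.~Fehm and E.~Paran. Split embedding problems over the open arithmetic disc. \emph{Trans. Amer. Math. Soc.}, 366:3535--3551, 2014.

\bibitem{Har} D.~Harbater. Galois covers of an arithmetic surface. \emph{Amer. J. Math.}, 110:849--885, 1988.

\bibitem{KJ} M.~Khawaja and F.~Jarvis. Fermat's Last Theorem over $\Q(\sqrt2,\sqrt3)$. arXiv preprint, 2022.

\bibitem{Kob} N.~Koblitz. Gamma function identities and elliptic differentials on Fermat curves. \emph{Duke Math. J.}, 45:87--99, 1978.

\bibitem{KR} N.~Koblitz and D.~Rohrlich. Simple factors in the Jacobian of a Fermat curve. \emph{Canad. J. Math.}, 30:1183--1205, 1978.

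\bibitem{PS} R.~Phillips and P.~Sarnak. The spectrum of Fermat curves. \emph{Geom. Funct. Anal.}, 1:80--146, 1991.

\bibitem{Pop1} F.~Pop. Embedding problems over large fields. \emph{Ann. of Math. (2)}, 144:1--34, 1996.

\bibitem{Pop2} F.~Pop. Henselian implies large. \emph{Ann. of Math. (2)}, 172:2183--2195, 2010.

\bibitem{ST} J.-P. Serre and J.~Tate. Good reduction of abelian varieties. \emph{Ann. of Math. (2)}, 88:492--517, 1968.

\bibitem{ShBook} G.~Shimura. \emph{Introduction to the arithmetic theory of automorphic functions}. Princeton University Press, 1971.

\bibitem{Shimura} G.~Shimura. Class fields over real quadratic fields and Hecke operators. \emph{Ann. of Math. (2)}, 95:130--190, 1972.

\bibitem{TY} F.-T. Tu and Y.~Yang. Defining equations of $X_0(2^{2n})$. arXiv:math/0702401, 2007.

\bibitem{Wiles} A.~Wiles. Modular elliptic curves and Fermat's Last Theorem. \emph{Ann. of Math. (2)}, 141:443--551, 1995.

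\end{thebibliography}

\end{document}
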